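\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\QQ}{\mathcal Q}

\begin{document}

\title{Water waves after impact: existence of Wagner's jets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two dimensional irrotational ideal fluid whose free surface strikes a flat rigid wall at a point of nonzero curvature. For symmetric analytic data we prove that the full nonlinear equations have a classical solution after the impact. The surface turns over at once, and two jets of infinite length run along the wall. The solution obeys the laws predicted by Wagner's theory: the turning points lie at $x\sim\pm2\sqrt t$, and the jets have thickness $\sim 8\pi t^4/|x|^5$. Without gravity, this also continues the head-on splash of two symmetric fluid masses as a potential flow.
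\end{abstract}

\section{Introduction}

We study what happens to a water wave after it hits a wall. The fluid has unit density and fills a domain $\Omega(t)\subset\{y>0\}$. Its velocity $v$ and pressure $p$ satisfy
\begin{equation}\label{euler}
v_t+v\cdot\nabla v=-\nabla p-g(0,1),\qquad \nabla\cdot v=\nabla^\perp\cdot v=0 .
\end{equation}
On the wall $y=0$ we require $v_2=0$. The free surface moves with the fluid, and $p=0$ there. The constant $g$ may have either sign. Seen upside down, the case $g<0$ is a gravity wave whose crest hits a horizontal deck.

Let $z(\xi,t)=x+iy$ be a conformal parameterization of the fluid, with the free surface at real $\xi$. Let $\Phi(\xi,t)$ be the complex potential. With $\pa=\xi\pa_\xi$, the complex velocity and the Eulerian time derivative of the potential are
$$U=v_1-iv_2=\pa\Phi/\pa z,\qquad \Psi=\Phi_t-Uz_t .$$
The pressure is $p=-\re\Psi-|U|^2/2-gy$. The problem is then reduced to two equations on the free surface:
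\begin{equation}\label{contour}
E_1:=\im(z_t\overline{\pa z}+\pa\Phi)=0,\qquad
E_2:=\re\Psi+\tfrac12|U|^2+g\im z=0 .
\end{equation}

Suppose that at $t=0$ the surface touches the wall at the origin, with curvature one and velocity $(0,-1)$. Formal asymptotics describe the flow for small $t>0$ in three parts. The bulk moves as if it were stopped by a plate of half-width $2\sqrt t$. Near each end of the plate the surface turns over. In a frame moving with the turning point the flow there is steady, and in the fixed frame it reads
\begin{equation}\label{root}
\pa z=\tfrac12t^{3/2}(\zeta+i)^2,\qquad U=\frac{2i}{\sqrt t\,(\zeta+i)},\qquad \zeta=\xi/t .
\end{equation}
This flow, called the jet root, feeds a thin jet in which the particles move freely. The question is whether \eqref{euler} has a solution of this kind.

\medskip
1. The description above goes back to Wagner \cite{Wagner}. It was developed by matched expansions by Cointe and Armand \cite{CA} and by Howison, Ockendon and Wilson \cite{HOW}; see also \cite{KP,Oliver}. The leading order laws in our theorem belong to this formal theory. For the entry of a wedge without gravity the flow is self-similar, so time can be eliminated \cite{Dob}, and existence is due to Fraenkel, McLeod and Keady \cite{FM,FK}. A blunt impact is not self-similar: the plate has size $t^{1/2}$ and the root has size $t^{3/2}$. To our knowledge, no existence theorem was available for the nonlinear equations in this case.

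2. The water wave problem is locally well posed while the surface is smooth and embedded \cite{Wu,Lannes}. Graphs can turn over \cite{CCFGL}, and a smooth surface can touch itself in finite time \cite{CCFGG,CS}. These splash solutions describe the fluid only up to the contact. The theory for surfaces with angled crests \cite{Wu2} does not cover a collision either, since after a collision the velocity is unbounded and the surface has new ends.

\medskip
We construct the solution for all symmetric analytic data with a nondegenerate contact. We do not prove uniqueness. We also do not treat oblique impact, bounded drops or curved walls.

The proof uses functions that are holomorphic in both space and time, in a domain that pinches at the point of impact. The loss of derivatives is absorbed by the distance to the boundary of this domain, as in the proofs of the Cauchy--Kowalewski theorem in \cite{Nagumo,Nishida}. Complex domains of variable width that pinch at a point were used for interface problems in \cite{CCFGL}. Section 2 contains the theorem and reduces it to linear estimates, which are proved in Sections 3 and 4.

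\section{Continuation after the impact}

Write $\br\xi=1+|\xi|$. We call $(z_0,\Phi_0)$ an \emph{impact datum} if, for some $r_0,\lambda_0>0$, the following hold.
\begin{itemize}
\item $z_0-\lambda_0\xi$ and $\Phi_0$ are holomorphic and bounded in $\{-r_0<\arg\xi<\pi+r_0\}\cup\{|\xi|<r_0\}$.
\item $z_0$ is injective and $z_0'\neq0$ in the closed upper half-plane, and $\im z_0\ge r_0\xi^2/\br\xi^2$ for real $\xi$.
\item $z_0/\xi$ and $\Phi_0$ are real on the imaginary axis.
\item $z_0=\xi+\frac i2\xi^2+O(\xi^3)$ and $\Phi_0=i\xi+O(\xi^2)$.
\end{itemize}
The third condition is symmetry in $x$. The fourth is obtained by scaling from any positive curvature and impact speed. An example is $z_0=\frac12(\xi+\frac{\xi}{1-i\xi})$, $\Phi_0=\frac{i\xi}{1-i\xi}$.

Let $\QQ$ be the open first quadrant, and put
$$c=2\sqrt t,\qquad L=\log(1+ic/\xi),\qquad Y=(1+\tfrac32tL)^{1/6}.$$

\begin{thm}\label{main}
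For every impact datum and every $g\in\R$ there is a real analytic solution of \eqref{euler} and its boundary conditions on an interval $0<t<t_0$, symmetric in $x$. The right half of $\Omega(t)$ is the image of $\QQ$ under a conformal map $z(\cdot,t)$. Uniformly in $\overline\QQ\setminus\{0\}$,
\begin{equation}\label{asym}
\begin{gathered}
z=Z_KY\,\frac{z_0}{\xi}\,(1+O(t^{1/5})),\qquad
\pa z=\frac{(\xi+it)^2z_0'}{Z_KY^5}\,(1+O(t^{1/5})),\\
U=\frac{Z_KY}{\xi+it}\Big(\frac{\Phi_0'}{z_0'}+O\big(t^{1/5}/\br\xi\big)\Big),
\end{gathered}
\end{equation}
where $Z_K=(\xi^2+4t+2K(t))^{1/2}$ and $K(t)=O(t^{6/5})$ is real. Moreover:
\begin{itemize}
\item[a.] As $t\to0$, $(z,\Phi_\xi)\to(z_0,\Phi_0')$ locally uniformly for $\xi\ne0$, and $v\mathbf 1_{\Omega(t)}$ tends to its initial value in $L^2_{loc}(\R^2)$.
\item[b.] The whole wall is wet. The free surface consists of two disjoint simple curves above it. They turn over at $x=\pm2\sqrt t\,(1+O(t^{1/5}))$, where the rescaled flow tends to \eqref{root}.
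\item[c.] The part $0<\xi\le t^{6/5}$ of the surface is a graph that extends to $x=+\infty$. On it
$$y=\frac{8\pi t^4}{x^5}(1+O(t^{1/5})),\qquad U=\frac xt(1+O(t^{1/5})).$$
\item[d.] For fixed $t$ and $\xi\to\infty$, $v=O(1/|z|)$ and $p+gy$ is bounded.
\end{itemize}
\end{thm}

If $g=0$, Schwarz reflection in the wall gives a potential flow with no wall. It starts from two fluid masses that touch at one point, and it joins them for $t>0$.

The proof has five steps.

\bigskip
\noindent\textbf{1. The unknowns and the complex domain.}
We look for $z=Z_Ke^a$ and $\Phi$, with $a$ and $\Phi$ holomorphic near $\overline\QQ\setminus\{0\}$ and real on the imaginary axis. That axis is then a streamline. It is sent to the wall below the zero of $Z_K$, and to the line $x=0$ above it. With
$$P=\frac{\pa z}{z}=\frac{\xi^2}{Z_K^2}+\pa a,\qquad Q=\frac{z_t}{z}=\frac{2+K'}{Z_K^2}+a_t,$$
equations \eqref{contour} become
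\begin{align}
E_1&=e^{2\Re a}\big[Z_K^2\Im(a_t\,\pa a^*)-(2+K')\Im\pa a+\xi^2\Im a_t\big]+\Im\pa\Phi,\label{E1}\\
E_2&=\Re\Big(\Phi_t-\frac QP\,\pa\Phi\Big)+\frac{\pa\Phi\,\pa\Phi^*}{2zz^*PP^*}+g\Im z.\label{E2}
\end{align}
Here $f^*$ is the holomorphic function that equals $\bar f$ for $\xi,t>0$. We write $\Re f=(f+f^*)/2$ and $\Im f=(f-f^*)/2i$, and keep $\re$, $\im$ for the usual real and imaginary parts. The approximate solution is
\begin{equation}\label{approx}
K=0,\qquad a^0=a_0+\log Y,\qquad \Phi^0=\Phi_0+2(Y^2-1),\qquad a_0=\log(z_0/\xi).
\end{equation}
We put $Z=(\xi^2+4t)^{1/2}$. Note that $a_0=i\xi/2+O(\xi^2)$, $|\pa a_0|+|\Im a_0|\lesssim|\xi|/\br\xi^2$ and $|1+\pa a_0|\approx1$.

We use the variables
$$\zeta=\xi/t=e^w,\qquad W=\frac{\zeta^2}4+\frac w2=\sinh\chi,\qquad T=1/t .$$
The derivative $\pa_t$ is taken at fixed $\xi$, and $\pa_T$ at fixed $\chi$. Let $\beta=1/100$, and let $\nu>0$ be a much smaller absolute constant. Fix a small angle $\theta_0$, depending on the datum, and put $d=\theta_0/10$. An angle $\theta\in(\theta_0,2\theta_0)$ will be chosen in Section 4, and $T_0$ will be large. The domain is $\Sigma\times\TT$, where
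$$\Sigma=\{|\im\chi|<d\},\qquad
\TT=\big\{\re T>T_0,\ |\im T|<\tan\theta\,(\varrho(\re T)-\varrho(T_0))\big\},\qquad \varrho(x)=x-x^{1-\nu}.$$
We call $\re\chi\ge0$ the \emph{body side} and $\re\chi\le0$ the \emph{jet side}. On the body side $\arg\xi=O(\theta_0)$. On the jet side $w$ fills a thin sector around the negative axis and $|\xi|\lesssim|t|$. Thus \eqref{approx} is holomorphic in the domain.

Transport along the surface will be modeled by
$$D=-\pa_T-B\pa_W=-\tau^{-1}(\pa_\chi+\tau\pa_T),\qquad B=1+\frac{2\cosh\chi}{T},\qquad \tau=\frac{\cosh\chi}{B}.$$
In bounds and weights, a complex quantity stands for its modulus. Constants do not depend on $T_0$. We have $\tau\approx\min(\br W,T)$. On the body side $Z\approx\xi+c$, $B\approx Z^2/t$ and $\tau\approx\xi^2/(tZ^2)$. On the jet side $B\approx Y^6$. Put
$$j=(YY^*)^4,\qquad J=\frac{t^2\pa W}{j}=\frac{\xi^2+t^2}{2j},\qquad \alpha=\frac{4\zeta}{(1+\zeta^2)^2},\qquad n=\frac{t\zeta}{1+\zeta^2}.$$
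The weights are as follows.
$$
\begin{array}{c|cccc|cc}
&\Lambda&\kappa&N_\varphi&N_m&S_1&S_2\\ \hline
\text{body side}&1&\tau^{-\beta}&\zeta/\br\xi&\tau^{1/2}/\br\xi&\xi Z/(c\br\xi)&Z^2/(t\xi\br\xi)\\
\text{jet side}&\br W&\tau^{\beta}&\br WB^{-2/3}&B^{-1/3}&tB^{-2/3}/\br W&B^{1/3}/t
\end{array}
$$
Here $\Lambda\approx dw/d\chi$. The quantities $S_1\approx JN_m/(t\tau)$ and $S_2\approx N_\varphi/(t\tau)$ are the sizes against which we measure $E_1$ and $E_2$. Finally,
$$\ep=|t|^{1/3},\qquad\delta=|t|^{1/5},\qquad \ell=|\tau|^\nu .$$
The exponent $C$ in $\ell^C$ is absolute and may change from line to line. We take $\nu$ so small that always $\ell^C\lesssim\tau^{\beta/10}$.

\bigskip
\noindent\textbf{2. The error and the linearization.}
We use the good unknown of Alinhac \cite{Alinhac,Lannes}. Write a variation with $K$ fixed as $X\pa z$ for $z$ and $F+X\pa\Phi$ for $\Phi$. Put $\eta=\Im X$, $\varphi=\Re F$, $\mu=\pa z\,\pa z^*\eta$, and
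$$V=\frac{U^*-z_t}{\pa z},\qquad b=\Re V,\qquad \Gamma=\pa\Psi+U^*\pa U-ig\,\pa z,\qquad \mathfrak a=\frac{\Im\Gamma}{\pa z\,\pa z^*}.$$
Then $E_1=-\pa z\,\pa z^*\Im V$ and $\pa E_2=\Re\Gamma$. The variation of $\Im(z_t\pa z^*)$ is $\mu_t+\pa\Im(z_tX^*\pa z^*)$. Those of $U$ and $\Psi$ are $\pa F/\pa z+X\pa U$ and $F_t-z_t\pa F/\pa z+X\pa\Psi$. Hence the variations of $E_1$ and $E_2$ are
\begin{equation}\label{lin}
\mu_t+\pa\big(b\mu+\Im F+E_1\Re X\big),\qquad
\varphi_t+b\,\pa\varphi-\mathfrak a\mu+\pa E_2\,\Re X+\frac{E_1\,\pa\Im F}{\pa z\,\pa z^*}.
\end{equation}

\begin{lemma}\label{background}
At the approximate solution, $E_i=O(\ep S_i)$ for $i=1,2$, and
$$(t-t^2b)\pa W=B(1+O(\ep)),\qquad \frac{t^2}J\big(J_t+\pa(bJ)\big)=O\Big(\frac\ep\tau\Big),\qquad t^2\mathfrak aJ=\alpha+O\Big(\frac{\ep N_\varphi}{\tau N_m}\Big).$$
The functions $(\pa_{K'}E_1+Jn/t^2)/S_1$, $\pa_{K'}E_2/S_2$ and $t\pa_KE_i/S_i$ are $O(\ep+1/\zeta)$ on the body side and $O(1)$ on the jet side. All of this holds for $|\im\chi|<2d$, $|\arg T|<4\theta_0$, $|T|>T_0/2$. By Cauchy's estimates the bounds may therefore be differentiated with $\pa_\chi$ and $T\pa_T$ in $\Sigma\times\TT$.
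\end{lemma}

\begin{proof}
We have $\pa L=-ic/(\xi+ic)$ and
$$\pa a^0=\pa a_0+\frac{t\pa L}{4Y^6},\quad a^0_t=\frac{L-\pa L/2}{4Y^6},\quad
\pa\Phi^0=\pa\Phi_0+\frac{t\pa L}{Y^4},\quad \Phi^0_t=\frac{L-\pa L/2}{Y^4}.$$
The expansions of $a_0$ and $\Phi_0$ give
\begin{equation}\label{P0}
Z^2P=(\xi+it)^2\,\frac{1+\pa a_0}{Y^6}\,(1+O(\ep)),\qquad
\pa\Phi^0=\frac{\xi+it}{Y^4}\big(\Phi_0'+O(\ep/\br\xi)\big).
\end{equation}
For real $t$ these two formulas also hold in $\overline\QQ$.

\emph{Body side, $\xi\lesssim1$.} Here $L=O(\log T)$, $\pa a^0=O(\xi)$, $\Im\pa a^0=\xi/2+O(\xi Z)$ and $\Im\pa\Phi^0=\xi+O(\xi Z)$. So \eqref{E1} gives $E_1=O(\xi Z\log T)$. Let $\ep_1=\ep+|Z|$. Up to factors $1+O(\ep_1)$ we have $Z^2Q=2$, $Z^2P=(\xi+it)^2$ and $U=iZ/(\xi+it)$. Up to errors $O(\ep_1/\xi+\log T)$ it follows that
$$\Psi=\frac{-2i}{\xi+it},\qquad \frac{UU^*}2=\frac{2t}{\xi^2+t^2},\qquad E_2=0,\qquad \Gamma=\frac{2i\xi}{\xi^2+t^2}.$$
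Also $V=-2/(\xi^2+t^2)+O(\ep_1/\xi^2)$. Since $\ep_1c/Z\lesssim\ep$, the claims about $E_i$, $b$, $J$ and $\mathfrak a$ follow. For the derivatives in $K$ and $K'$, note that
$$\pa_{K'}E_1=-\frac\xi2+O(\xi Z),\qquad \pa_KE_1=O(\xi\log T),\qquad \pa_{K'}E_2=-\frac t{\xi^2+t^2}+O(\ep_1/\xi).$$
Moreover $t\pa_K$ changes $Z_K^2P$ and $Z_K^2Q$ by relative amounts $O(1/\zeta+t\log T)$, and $UU^*=O(S_2/\zeta)$.

\emph{Body side, $\xi\gtrsim1$.} No cancellation is needed. We have $E_1=O(1+c\xi)$ and $\Gamma=O(\xi)$, while $E_2$, $V$ and the derivatives of $E_i$ in $K,K'$ are $O(1)$. On the other hand $S_1\approx\xi/c$ and $S_2\approx1/t$.

\emph{Jet side.} First drop all positive powers of $\xi$. This leaves $L=\log(ic/\xi)$, $z=cY$, $\Phi=z^2/2t-2$ and $U=z/t$. Hence
$$E_2=\frac{(\Im z)^2}{t^2}+g\Im z,\qquad \Gamma=\Big(\frac{z^*-z}{t^2}-ig\Big)\pa z,\qquad
V=-\frac{2(1+tL)}{t^2}+\frac1{2t}+\frac{z^*-z}{t\,\pa z}.$$
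Now $\pa z=-\frac12t^{3/2}Y^{-5}$, $\Im L=\pi/2$, and $z^*-z=z(w+i\pi)-z(w)=i\pi\pa z\,(1+O(t/B))$. Therefore $\Im V=O(1/B)$ and $b=-2t^{-2}(1+t\Re L)+O(1/t)$, with $\Re L=2\cosh\chi+O(\log T)$. Up to a factor $1+O(t)$ we have $J=\frac12t^2u^{-4/3}$, where $u=1+\frac32t\Re L$. The leading terms of $J_t$ and of $-\pa(bJ)$ are both $\frac t3u^{-4/3}+\frac{2t}3u^{-7/3}$. This proves the claims about $E_i$, $b$, $J$ and $\mathfrak a$ for the reduced expressions.

The dropped terms carry a factor $\zeta$, so they are negligible for $|w|\ge\log^2T$. For smaller $|w|$ we have $Y=1+O(t\log^2T)$. There they agree with the corresponding terms of \eqref{root}, up to relative errors $O(\ep\zeta^{1/2})$. For \eqref{root} the leading order computation above gives exactly $E_1=E_2=0$, $b=-2/(\xi^2+t^2)$, $bJ=-1$ and $t^2\mathfrak aJ=\alpha$.

Finally, each term of \eqref{E1} is $O(\Lambda S_1)$ before the imaginary part is taken, and each term of \eqref{E2} is $O(S_2)$. The same holds after applying $\pa_{K'}$ or $t\pa_K$. Since $f^*(w)=f(w+i\pi)$ for the functions involved, the imaginary part gains a factor $1/\Lambda$.
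\end{proof}

\medskip
\noindent\textbf{3. The linear problem.}
Let $\nabla=(\pa_\chi,\tau\pa_T)$ and
$$\mathfrak d=\min\big(d-|\im\chi|,\ \operatorname{dist}(T,\pa\TT)/|\tau|\big).$$
For a weight $\omega$, let $\XX(\omega)$ be the space of holomorphic functions in $\Sigma\times\TT$ with
$$|f|\lesssim\omega,\qquad|\nabla f|\lesssim\omega\,\mathfrak d^{\nu-1}.$$
By the Hardy--Littlewood argument, the second bound is equivalent to local $\nu$-H\"older continuity, with constant $O(\omega)$, for the distance $|\chi-\chi'|+|T-T'|/|\tau|$. We say that $f\in\YY(\omega)$ if the primitive $\int_x^\chi f\,d\chi'$ satisfies the bounds of $\XX(\omega)$ for $|\re\chi-x|\le1$, uniformly in $x\in\R$. In that case $|f|\lesssim\omega\mathfrak d^{\nu-1}$. We have
$$\XX(\omega)\subset\YY(\omega),\qquad\XX(\omega)\XX(\omega')\subset\XX(\omega\omega'),\qquad\XX(\omega)\YY(\omega')\subset\YY(\omega\omega').$$
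For the last inclusion, write the increment in $T$ of $\int f\pa_\chi G$ as $\int\Delta f\,\pa_\chi G+\int f\pa_\chi\Delta G$. Integrate the second term by parts, and use that $(d-|\im\chi|)^{\nu-1}$ is integrable.

The unknowns are $\varphi$, $m=\mu/J$ and $K$. From them we define $\eta=Jm/(\pa z^0\pa z^{0*})$ and, for $0<\im w<\pi$,
\begin{equation}\label{FX}
F=\frac i\pi\int_\R\frac{\varphi(w')\,dw'}{\sinh(w-w')},\qquad
X=\frac1\pi\int_\R\eta(w')\big[\coth(w'-w)-\coth(w'-w_c)\big]dw',
\end{equation}
where $w_c=\log(ic/t)$. For real $t$ and real densities, both functions are real on $\im w=\pi/2$. Their continuations satisfy $\Im X=\eta$ and $F=\varphi+iH\varphi$, with
$$H\varphi=\frac1\pi\,PV\!\int\frac{\varphi(w')\,dw'}{\sinh(w-w')}.$$
We set
\begin{equation}\label{pert}
a=a^0+\tilde a,\quad\tilde a=XP^0,\qquad \Phi=\Phi^0+\tilde\Phi,\quad\tilde\Phi=F+X\pa\Phi^0 .
\end{equation}
The pole of $P^0$ at $\xi=ic$ is cancelled because $X(w_c)=0$.

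We have to solve $\mathcal E:=(t^2E_1/J,\ t^2E_2)=0$. Note that $t^2(\pa_t+b\pa)=-\pa_T-(t-t^2b)\pa W\,\pa_W$. By \eqref{lin} and Lemma \ref{background}, the main part of the linearization of $\mathcal E$ is
\begin{equation}\label{model}
\LL(\varphi,m,K)=\big(Dm+j\,\pa_WH\varphi-nK',\ \ D\varphi-\alpha m\big)+r_K .
\end{equation}
Here $r_K$ collects all the other linear terms in $K$ and $K'$. Put
$$\omega_\varphi=t^{5/4}\kappa N_\varphi,\qquad\omega_m=t^{5/4}\kappa N_m,\qquad\tilde\omega=t^{5/4}\max(\kappa,1)N_m,$$
$$\FF=\big(\XX(\Lambda\omega_m/\tau)\cap\YY(\omega_m/\tau)\big)\times\XX(\omega_\varphi/\tau).$$

\begin{thm}\label{linear}
For large $T_0$, the operator $\LL$ has a linear right inverse $\mathcal R$ on $\FF$ that commutes with $*$. If $(\varphi,m,K)=\mathcal Rf$, then $K(0)=0$, $\varphi$ is bounded on the body side, and, with norms $O(\|f\|_\FF)$,
$$\nabla\varphi\in\XX(\ell^C\omega_\varphi),\quad m\in\XX(\ell^C\tilde\omega),\quad\nabla m\in\XX(\ell^C\Lambda\tilde\omega),\quad\tau\pa_Tm\in\YY(\ell^C\tilde\omega),\quad K'\in\XX(\ell t^{1/4}).$$
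\end{thm}

\begin{lemma}\label{recon}
Under these bounds, each function below and its conjugate belongs to $\XX(\delta\omega)$, with norm $O(\|f\|_\FF)$, for the indicated weight $\omega$.
$$
\begin{array}{c|cccc}
&X&\pa X,\ \eta&X_t&\pa F\\ \hline
\text{body side}&cZ/\xi&cZ/(\xi\br\xi)&Z^2/(t\xi^2)&\xi/\br\xi\\
\text{jet side}&\br W&1&B/t^2&tB^{-2/3}
\end{array}
$$
\end{lemma}

The lemma is proved in Section 3 and the theorem in Section 4.

\bigskip
\noindent\textbf{4. The fixed point.}
Let $f=f^*$, $\|f\|_\FF\le1$ and $(\varphi,m,K)=\mathcal Rf$. Then $K'$ and $K/t$ lie in $\XX(\delta)$. On the body side $P^0\approx\xi^2/Z^2$ and $\Im P^0=O(\xi/\br\xi^2)$. On the jet side $P^0\approx t/B$. So Lemma \ref{recon} puts the following functions in $\XX(\delta\omega)$:
\begin{equation}\label{table}
\begin{array}{c|ccccc}
&\tilde a&\pa\tilde a,\ \Im\tilde a&\tilde a_t&\Im\tilde a_t&\pa\tilde\Phi\\ \hline
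\text{body side}&c\xi/Z&c\xi/(Z\br\xi)&1/t&Z^2/(t\xi\br\xi^2)&\xi/\br\xi\\
\text{jet side}&1&t/B&1/t&1/t&tB^{-2/3}
\end{array}
\end{equation}
For $\Im\tilde a_t$ on the body side we differentiated $\Im\tilde a=\eta\Re P^0+\Re X\,\Im P^0$ and used the bound on $\nabla m$.

Let $R_i$ be the remainder of $E_i$ after its constant and linear terms in $(\tilde a,\tilde\Phi,K)$ are removed.

By \eqref{table}, $z$ and $P$ change by factors $1+O(\delta)$, and $Q$ changes by $O(\delta/t)$. The term $\Phi_t$ in \eqref{E2} is linear. The other terms stay $O(S_2)$ even if $\delta$ is replaced by a small constant. Cauchy's estimate in these finitely many variables gives $R_2\in\XX(\delta^2S_2)$.

On the body side, the bracket in \eqref{E1} is $O(S_1)$ at the approximate solution. Its linear part is $O(\delta S_1Z/(c\br\xi))$, and its higher order part is $O(\delta^2S_1)$. The factor $e^{2\Re a}$ changes by $O(\delta c\xi/Z)$. Hence $R_1\in\XX(\delta^2S_1)$ there.

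On the jet side, the same count of sizes gives $R_1\in\XX(\delta^2\Lambda S_1)$. Let $u$ run over $a^0$, $\tilde a$ and their first derivatives. The remainder $R_1$ vanishes when every $u^*$ is replaced by $u$. It is therefore a sum of terms, each containing a factor
$$u^*-u=\pa\int_w^{w+i\pi}u\,dw' .$$
For large $|w|$ this factor gains $1/\Lambda$ in the space $\YY$. For bounded $w$ there is nothing to gain. The product rule gives $R_1\in\YY(\delta^2S_1)$.

By Lemma \ref{background}, $\|\mathcal E(0)\|_\FF\lesssim T_0^{\beta-1/12}$. By \eqref{lin} and Lemmas \ref{background} and \ref{recon}, the difference between the linearization and $\LL$, composed with $\mathcal R$, has norm $O(T_0^{\beta-1/12})$. The remainders contribute $O(T_0^{\beta-3/20})$, and their Lipschitz constants in $f$ obey the same bound. Thus
$$f\mapsto f-\mathcal E(\mathcal Rf)$$
is a contraction of $\{f=f^*,\ \|f\|_\FF\le1\}$ for large $T_0$. Its fixed point solves \eqref{contour} for $\xi>0$ and $0<t<1/T_0$.

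\bigskip
\noindent\textbf{5. The fluid domain.}
Now let $t$ be real and small. The functions
$$\tilde a,\qquad Z_K^2Y^6(\xi+it)^{-2}\pa\tilde a,\qquad Y^4(\xi+i)(\xi+it)^{-1}\pa\tilde\Phi$$
are $O(\delta)$ for real $\xi$, by \eqref{table} and symmetry. By \eqref{FX} they grow at most polynomially in $w$. The Phragm\'en--Lindel\"of principle makes them $O(\delta)$ in the upper half-plane. With \eqref{P0} this proves \eqref{asym}.

For $\xi>0$, \eqref{table} also gives
\begin{equation}\label{argz}
\arg z=(\im a_0+\arg Y)(1+O(\delta))\in(0,\pi/2).
\end{equation}
We check that this curve is simple. For $\zeta\le1/2$ we have $\re P<0$, so $|z|$ is strictly monotone. For $t/4\le\xi\le r$, with $r$ small and fixed, we have $\im\pa a\approx\xi$, so $\arg z$ is strictly increasing. By \eqref{argz}, $\arg z\le t(\pi/8+1/8+o(1))$ for $\zeta\le1/4$, while $\arg z=t(\pi/8+1/4+o(1))$ at $\zeta=1/2$. So $z$ is injective on $(0,r]$. For fixed $r_1\ll r$, it is injective on $[r_1,\infty)$, because $z_\xi/z_0'\to1$ uniformly there and $z_0$ is bi-Lipschitz. The parts $\xi\le r_1$ and $\xi\ge r$ are separated by their heights.

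The harmonic function $\arg z$ is bounded, so $z(\QQ)\subset\QQ$ by the maximum principle. Also $z\to\infty$ as $\xi\to0$ or $\infty$. The curve $z(\R_+)$ divides $\QQ$ into two components, and on each of them the number of preimages is constant. This number is one near the origin, because $z$ vanishes only at the zero of $Z_K$. It drops by one across the curve. Hence $z$ is a conformal map onto the component adjacent to the origin. Reflection in $x=0$ gives $\Omega(t)$ and a holomorphic $U$, and \eqref{contour} gives \eqref{euler} with its boundary conditions.

Statement b follows from \eqref{asym}. For c, use $x=c|Y|(1+O(\delta))$, $\arg Y=\frac{\pi t}{8|Y|^6}(1+O(\delta))$ and \eqref{argz}. For d, note that $\Phi_t$, $z_t/z$ and $zU$ are bounded as $\xi\to\infty$. Finally, \eqref{asym} gives the convergence in a for $\xi\neq0$, and
$$\int_{\QQ\cap\{|\xi|<r\}}|\Phi_\xi|^2\lesssim r^2+t^2\log\frac1t+t^2\int_0^\infty(1+ts)^{-4/3}ds\lesssim r^2+t .$$
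So no kinetic energy concentrates as $t\to0$, and the convergence holds in $L^2_{loc}$. This proves Theorem \ref{main}, given Theorem \ref{linear} and Lemma \ref{recon}.

\section{Transport in the complex domain}

In this section we invert $D$ with a gain of one derivative. We then estimate the integrals \eqref{FX}.

\begin{lemma}\label{transport}
Let $\omega$ be $\ell^C$ times one of $\omega_\varphi$, $\Lambda\omega_m$, $\Lambda\tilde\omega$. For $f\in\XX(\omega/\tau)$, the equation $Du=f$ has a solution $u=D^{-1}f$ with $\nabla u\in\XX(\ell^C\omega)$. On the body side, $|u|\lesssim\omega$ for $|W|\ge|T|$. For $|W|\le|T|$ on that side, $|u|$ is bounded by the size of $\omega$ at $|W|=|T|$.

Suppose also that $f\in\YY(\ell^C\tilde\omega/\tau)$, and that $|u|\lesssim t^{5/4}$ for $|\re\chi|\le1$. Then $u\in\XX(\ell^C\tilde\omega)$ and $\tau\pa_Tu\in\YY(\ell^C\tilde\omega)$ on the jet side.
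\end{lemma}

\begin{proof}
Characteristics satisfy $dT=\tau\,d\chi$. We follow them with $\re\chi$ increasing, which is backward in time, and let $\sigma$ be the increment of $\re\chi$.

We have $1/\tau=1/\cosh\chi+2/T$ and $|\arg\cosh\chi|\le d$. Also $|\arg T|$ is smaller than the angle of the edges of $\TT$, at abscissa $\re T$, by a constant times $T^{-\nu}$. So $|\arg\tau|$ is smaller than that angle by at least a constant times $T^{-\nu}+B^{-1}\gtrsim1/\ell$. In particular the paths with $\im\chi$ constant stay in the domain. So do the tilted paths
$$d\chi=(1-ic_1\ell^{-1}\im\chi)\,d\sigma,$$
for small $c_1>0$. Along a tilted path,
\begin{equation}\label{gain}
\mathfrak d(\sigma)\gtrsim\mathfrak d(0)+\sigma/\ell\quad(\sigma\le1),\qquad\mathfrak d(\sigma)\gtrsim1/\ell(\sigma)\quad(\sigma\ge1).
\end{equation}

On either kind of path, $T$ changes by a bounded factor while $|W|\le|T|$. For $|W|\ge|T|$ we have $T\approx e^{\sigma/2}T(0)$. In that range $\xi$ is constant up to a bounded factor on the body side. On the jet side the same is true of $s=tB^{-1/3}$.

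Define $u=\int_0^\infty\tau f\,d\sigma$ along the path with $\im\chi$ constant. This is a holomorphic solution. On the body side $\omega$ grows exponentially in $\sigma$ until $|W|\approx|T|$, and then decays exponentially. This gives the bounds on $|u|$.

The derivative $u_W$ satisfies
\begin{equation}\label{uW}
(\pa_\chi+\tau\pa_T+\tau B_W)u_W=-\tau f_W=O\big(\omega\br W^{-1}\mathfrak d^{\nu-1}\big),\qquad B_W=\frac{2\tanh\chi}T.
\end{equation}
The integrating factor varies like $T^2$ on the body side and like $T^{-2}$ on the jet side. Apart from $\ell^C$, its product with $\omega/\br W$ behaves as follows.
\begin{itemize}
\item On the body side it is $t^{1/4}/(\xi\br\xi)$ times $\kappa$, $\kappa B^{-1/2}$ or $B^{-1/2}$.
\item On the jet side it is $\kappa t^{5/4}s^2$ or $\kappa t^{9/4}s$.
\end{itemize}
Each of these decays exponentially in $\sigma$. We integrate \eqref{uW} along the tilted path and use \eqref{gain}. This gives $|u_W|\lesssim\ell^C\omega/\br W$.

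Next express $u_W$ at a point through its value at $\sigma=1$ and the integral over $0\le\sigma\le1$. Use the same increments of $\chi$ for nearby points, and differentiate. By Cauchy's estimates and \eqref{gain},
$$|\nabla u_W|\lesssim\frac{\omega}{\br W}\Big(\ell^C+\int_0^1(\mathfrak d+\sigma/\ell)^{\nu-2}d\sigma\Big)\lesssim\frac{\ell^C\omega}{\br W}\,\mathfrak d^{\nu-1}.$$
So $\pa_\chi u\in\XX(\ell^C\omega)$, and the equation gives the same for $\tau\pa_Tu$.

For the last statement, apply these two arguments to $u$ itself. The right side is $O(\ell^C\tilde\omega\,\mathfrak d^{\nu-1})$, and $\tilde\omega\approx\kappa t^{1/4}s$ decays exponentially on the jet side. The value carried from $\re\chi=0$ is $O(s^{5/4})=O(\tilde\omega)$. The bound for $\tau\pa_Tu$ again comes from the equation.
\end{proof}

\begin{lemma}\label{conj}
If $\pa_\chi\varphi\in\XX(\ell^C\omega_\varphi)$, then $H\varphi$ and $\pa H\varphi$ lie in $\XX(\ell^C\omega_\varphi/\Lambda)$. In particular
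$$j\,\pa_WH\varphi\in\XX(\ell^C\Lambda\omega_m/\tau)\cap\YY(\ell^C\omega_m/\tau).$$
\end{lemma}

\begin{proof}
In the $w$ plane, the lines $\im\chi=\text{const}$ are graphs of small slope. Given $w$, move the contour of integration to such a line $\gamma_w$, at a small fixed distance from $w$ and shifted toward the middle of $\Sigma$. Up to the residue $\pm if(w)$, the integral for $Hf$ is then nonsingular, and
\begin{equation}\label{Hbound}
|Hf(w)|\lesssim|f(w)|+\int_{\gamma_w}e^{-|\re(w-w')|}|f(w')||dw'| .
\end{equation}
Since $H$ annihilates constants, $H\varphi$ obeys a bound of the same type in terms of $\pa\varphi$. Also $H$ commutes with $\pa$.

The weight $\omega_\varphi/\Lambda$ varies polynomially in $w$ on the jet side. On the body side it grows like $\zeta^{1-2\beta}$ for $\xi\le c$, grows like $\zeta$ for $c\le\xi\le1$, and is constant afterwards. So \eqref{Hbound} preserves it, up to a logarithm from the middle range that is absorbed by $\ell$. We apply \eqref{Hbound} to the next derivative in $w$ to obtain the H\"older bound in $\chi$. We apply it to increments in $T$ to obtain the H\"older bound in $T$. The latter costs a factor $\ell$, because $\tau(w)/\tau(w')\lesssim\tau(w)$.

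The last assertion follows from $jN_\varphi/(\Lambda\br W)\lesssim N_m/\tau$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{recon}]
All factors $\kappa$, $\ell^C$ and $\log T$ are absorbed when $t^{1/4}$ is replaced by $\delta$. We omit the factor $\delta$ below. The bound on $\pa F$ is Lemma \ref{conj}. The bounds on $\eta$ and $\pa\eta$ follow from those on $m$.

Move the contour in the formula for $X$ as above. The residue is $0$ or $2i\eta(w)$. The kernel is $O(e^{-2\rho})$, where $\rho$ is the distance from $\re w'$ to the interval between $\re w$ and $\re w_c$. Its derivative in $w$ is $O(e^{-2|\re(w-w')|})$. Integrating the weight of $\eta$ against these kernels gives the bounds on $X$ and $\pa X$.

Since $X_t=-T^2\pa_TX-T\pa X$, it remains to estimate $\pa_TX$. The motion of $w_c$ contributes $O(c/T)$. On the body side $\pa_T\eta=O(cZ/(\tau\xi\br\xi))$, and the kernel bound gives $\pa_TX=O(\zeta^{-2}+1/T)=O(1/\tau)$. On the jet side $\pa_T\eta\in\XX(B)\cap\YY(1/\tau)$, so the residue is $O(B)$. In the integral, the kernel times $dw'/d\chi'$ has size and total variation $O(\Lambda)$ on each unit interval of $\re\chi'$. After an integration by parts, such an interval contributes $O(\Lambda/\tau)=O(B)$. The sum over the intervals is $O(B\log T)$.

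The H\"older bounds follow as in Lemma \ref{conj}. The conjugates are $X^*=X-2i\eta$ and $F^*=2\varphi-F$.
\end{proof}

\section{Inversion at the jet root}

In this section we prove Theorem \ref{linear}. The difficulty is the term $\alpha m$ in \eqref{model}, which is localized at the root but is not small. We first study it with the coefficients frozen at $B=j=1$. At frequency zero there is one obstruction, and we remove it by choosing $K$.

Let $\ZZ$ be the space of holomorphic functions in $\Sigma$ with
$$|q|+|\pa_\chi q|\lesssim|\zeta|^{1/2}\br\zeta^{-5/2-\beta}.$$
On functions proportional to $e^{-\lambda T}$, the frozen transport operator is $D_\lambda=\lambda-\pa_W$. For $|\arg\lambda|<\pi/2-2d$, and for $\lambda=0$, put
$$D_\lambda^{-1}q=\int_W^\infty e^{-\lambda(W'-W)}q\,dW',\qquad \KK(\lambda)=\alpha\,D_\lambda^{-1}\pa_WHD_\lambda^{-1}.$$
The integral is taken with $\im\chi$ constant, so that $\re(\lambda(W'-W))\gtrsim|\lambda||W'-W|$.

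\begin{lemma}\label{frozen}
The map $(q,s)\mapsto q+\KK(0)q-s\alpha$ from $\ZZ\times\C$ to $\ZZ$ is onto. In the sector $|\arg\lambda|\le\pi/2-\theta_0/2$, the inverse $(I+\KK(\lambda))^{-1}$ is meromorphic with finitely many poles. It is $O(|\lambda|^{-1/2})$ at zero and $I+O(1/|\lambda|)$ at infinity.
\end{lemma}

\begin{proof}
Let $\|q\|_\ZZ\le1$, $\varphi=D_\lambda^{-1}q$ and $\psi=H\varphi$. We use \eqref{Hbound} and the identities $\pa_WD_\lambda^{-1}=D_\lambda^{-1}\pa_W=-I+\lambda D_\lambda^{-1}$. They show that $\varphi$, $\psi$, $D_\lambda^{-1}\psi_W$ and their derivatives in $\chi$ are $O(\zeta^{-\beta}/\br\lambda)$ on the body side and $O(\br W^C/\br\lambda)$ on the jet side. For fixed $\lambda$ their second derivatives are bounded for bounded $\re\chi$.

Since $\alpha$ decays faster than the weight of $\ZZ$ at both ends, $\KK(\lambda)$ is compact. It is holomorphic in $\lambda$ and $O(1/|\lambda|)$ at infinity. By dominated convergence it is norm continuous at zero.

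Suppose that $q+\KK(0)q=s\alpha$. We may assume $q^*=q$ and $s\in\R$. Since $q=-\varphi_W$ and $\KK(0)q=-\alpha\psi$, the equation reads
$$(1+\zeta^2)\varphi_\zeta+2\psi=-2s\qquad(\zeta>0).$$
As in the classical perturbation theory of free streamlines \cite{FoxM}, we continue it into the fluid. With $F=\varphi+i\psi$, put
$$G=(1+\zeta^2)F_\zeta-2iF .$$
The function $G+\frac{4is}\pi\log(-i\zeta)$ is imaginary on both sides of the quadrant. By reflection it is even and holomorphic in $\C\setminus\{0\}$. It is $O(|\zeta|^{-1/2})$ at zero and $O(|\zeta|^{1-\beta})$ at infinity, so it is constant. But
$$G_\zeta=(1+\zeta^2)F_{\zeta\zeta}+2(\zeta-i)F_\zeta$$
vanishes at $\zeta=i$. Hence $s=0$ and $G$ is constant. Since $F$ vanishes at infinity, it is a multiple of $i/(\zeta+i)$.

Thus the kernel of $I+\KK(0)$ is spanned by one function $q_0$, with $\varphi_0=1/(1+\zeta^2)$ and $\psi_0=\zeta/(1+\zeta^2)$. Also $\alpha$ is not in the range. The index is zero, so the first claim follows.

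On the body side $q_0=O(\br W^{-2})$. Using $|e^{-u}-1|\lesssim|u|^{3/4}$ for $\re u\ge0$, we find that $D_\lambda^{-1}q_0-\varphi_0$ is $O(\lambda^{3/4}\br W^{-1/4})$ on the body side and $O(\lambda^{3/4}\br W^{3/4})$ on the jet side. Therefore, in $\ZZ$,
$$(I+\KK(\lambda))q_0=\alpha\,\lambda D_\lambda^{-1}\psi_0+O(|\lambda|^{3/4})=\tfrac12\sqrt{\pi\lambda}\;\alpha+o(|\lambda|^{1/2}),$$
where we used $\psi_0\sim1/(2\sqrt W)$. Let $q_1$ range over a closed complement of $q_0$. The map $(q_1,s)\mapsto(I+\KK(\lambda))(q_1+s\lambda^{-1/2}q_0)$ then converges in norm to an isomorphism as $\lambda\to0$. This gives the bound at zero. The analytic Fredholm theorem gives the rest.
\end{proof}

We now fix $\theta\in(\theta_0,2\theta_0)$ so that no pole lies on $|\arg\lambda|=\pi/2-\theta$.

For $f\in\FF$ define
$$\mathbf u[f]=(\varphi,m,0),\qquad\varphi=D^{-1}f_2,\qquad m=D^{-1}(f_1-j\pa_WH\varphi).$$
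Lemmas \ref{transport} and \ref{conj} give $\nabla\varphi\in\XX(\ell^C\omega_\varphi)$ and $\nabla m\in\XX(\ell^C\Lambda\omega_m)$. Moreover
\begin{equation}\label{free}
\LL\mathbf u[f]=f-(0,\alpha m).
\end{equation}
The next lemma shows that a small change of $K$ produces any slowly varying value of $m$ at the root. Its Abel equation is a linearized form of Wagner's condition \cite{Wagner}.

\begin{lemma}\label{abel}
Let $1\le M\le T_0$. Let $s$ be holomorphic in $\TT$, with
$$|s(T)|\le|T|^{-3/4-\beta/2},\qquad|s(T)-s(T')|\le\frac{|T|^{-5/4}\Delta}{(M+\Delta)^{(1+\beta)/2}}\quad\text{for }\Delta=|T-T'|\le|T|/2 .$$
Then there is $\mathbf u_s=(0,m_s,K_s)$, linear in $s$, such that
$$\|\LL\mathbf u_s+(0,\alpha s)\|_\FF\lesssim M^{-\beta/2}.$$
With constants $O(M^{-\beta/2})$, we have $K_s'\in\XX(\ell t^{1/4})$, $\nabla m_s\in\XX(\ell^C\Lambda\tilde\omega)$ and $|m_s(0,T)-s(T)|\lesssim t^{5/4}$.
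\end{lemma}

\begin{proof}
Regard $s$ as a function of $t$, and integrate along the ray from $0$ to $t$. Set $K_s(0)=0$ and
$$K_s'=k=\frac{2s(t)}{\pi\sqrt t}+\frac1\pi\int_0^t\frac{s(t)-s(t')}{(t-t')^{3/2}}dt',\qquad\text{so that}\qquad\int_0^t\frac{k(t')\,dt'}{2\sqrt{t-t'}}=s(t).$$
For $t'$ near $t$ we have $|t-t'|\approx t^2\Delta$. Hence
$$|k|\lesssim t^{1/4}\Big(T^{-\beta/2}+\int_0^\infty\frac{d\Delta}{\Delta^{1/2}(M+\Delta)^{(1+\beta)/2}}\Big)\lesssim t^{1/4}M^{-\beta/2}.$$
Under a shift of $T$ by $\Delta_0\le1$, the numerator $s(t)-s(t')$ changes by $O(t^{5/4}M^{-1/2}\min(\Delta_0,\Delta))$. So $k$ is $\frac12$-H\"older in $T$ with constant $O(t^{1/4}M^{-\beta/2})$. This is the bound on $K_s'$. By Lemma \ref{background} it gives $\|r_K\|_\FF\lesssim M^{-\beta/2}$.

Put $m_s=D^{-1}(nk)$. Since $\tau n\lesssim tN_m$, Lemma \ref{transport} bounds $\nabla m_s$. We have $m_s(0,T)=\int nk\,dT'$ along the characteristic from $(0,T)$, on which $W$ is real. On it
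$$\frac{d}{dT'}(t'+t'^2W)=2t'^3e^{-\chi},\qquad\text{so}\qquad t'^2W=t-t'+O\big(t^3\log(2+\min(W,T))\big).$$
For $W\ge1$ we also have $n=t'/(2\sqrt W)+O(t'W^{-3/2}\log(2+W))$. Thus $n\,dT'$ differs from $-dt'/(2\sqrt{t-t'})$ by a measure of total mass $O(t)$. After deforming the path to the ray, we obtain $|m_s(0,T)-s|\lesssim t^{5/4}M^{-\beta/2}$.

Together with the bound on $\nabla m_s$, this puts $m_s-s$ in $\XX(t^{5/4}\ell^C\tau^{1/2})$ on the body side, with norm $O(M^{-\beta/2})$. On the jet side the same holds with a power of $\br W$ in place of $\ell^C\tau^{1/2}$. Multiplication by $\alpha$ gives $\|(0,\alpha(m_s-s))\|_\FF\lesssim M^{-\beta/2}$.
\end{proof}

Let $\mathcal C$ be the space of holomorphic maps $h:\TT\to\ZZ$ whose norm, and whose $\nu$-H\"older constant on unit discs, are $O(t^{5/4})$. Then $h\mapsto(0,h)$ is bounded from $\mathcal C$ to $\FF$.

\begin{lemma}\label{local}
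Let $\ep_0>0$. For large $T_0$ there is a linear map $h\mapsto(q,s)$ on $\mathcal C$, with $\|q\|_{\mathcal C}+\sup|T^{5/4}s|\lesssim\|h\|_{\mathcal C}$, such that
$$\big\|\LL(\mathbf u[0,q]+\mathbf u_s)-(0,h)\big\|_\FF\le\ep_0\|h\|_{\mathcal C}.$$
\end{lemma}

\begin{proof}
Let $\|h\|_{\mathcal C}\le1$ and $A=-\pa_T$. For a large $M'$ write $h=h_1+h_2$, where
$$h_1=(1+M'A)^{-1}h=\int_0^\infty e^{-r}h(T+M'r)\,dr .$$

\emph{Low frequencies.} By Lemma \ref{frozen} we can solve $q_1+\KK(0)q_1-s\alpha=h_1$ at each $T$, with a fixed bounded right inverse. Then $q_1$ and $s$ are $O(t^{5/4})$, and their derivatives in $T$ are $O(t^{5/4}/M')$. Up to a constant factor, Lemma \ref{abel} applies to $s$ with $M=M'$.

\emph{High frequencies.} Choose $\theta_1<\theta_2<\theta$ so close to $\theta$ that there is no pole with $\pi/2-\theta\le|\arg\lambda|\le\pi/2-\theta_1$. For large $T_0$, the domain $\TT$ is invariant under translations by $r$ with $|\arg r|\le\theta_2$. Integration along these directions gives
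$$(A-\lambda)^{-1}h=\int_0^\infty e^{\lambda r}h(T+r)\,dr,\qquad\|(A-\lambda)^{-1}\|_{\mathcal C\to\mathcal C}\lesssim\frac1{|\lambda|}\quad\text{for }|\arg\lambda|\ge\frac\pi2-\theta_1 .$$

Let $\lambda_l$ be the poles with $|\arg\lambda_l|<\pi/2-\theta$, repeated according to their order. Put $\Pi(\lambda)=\prod_l(\lambda-\lambda_l)/(\lambda+1)$. The formula
$$-\int_{T_0}^Te^{-\lambda_l(T-T')}h(T')\,dT'$$
is a bounded right inverse of $A-\lambda_l$, because the path can be chosen with slope at most $\tan\theta$. So there is $h'$, bounded in $\mathcal C$, with $\Pi(A)h'=h$.

The symbol
$$G(\lambda)=\Pi(\lambda)\,\frac{M'\lambda}{1+M'\lambda}\,(I+\KK(\lambda))^{-1}$$
is holomorphic for $|\arg\lambda|\le\pi/2-\theta_1$. Moreover $G(\lambda)-\lambda/(1+\lambda)=O(\min(|\lambda|^{1/2},|\lambda|^{-1}))$. The Dunford integral of this difference against $(\lambda-A)^{-1}$, over the two boundary rays, therefore converges in norm (see \cite{Haase}). We set $q_2=G(A)h'$.

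In the same way, the symbols $D_\lambda^{-1}G$ and $-D_\lambda^{-1}\pa_WHD_\lambda^{-1}G$ define functions $\varphi_\infty$ and $m_\infty$. They are $O(t^{5/4}\zeta^{-\beta})$ on the body side, and they satisfy
\begin{equation}\label{limit}
(A-\pa_W)\varphi_\infty=q_2,\qquad(A-\pa_W)m_\infty=-\pa_WH\varphi_\infty,\qquad q_2-\alpha m_\infty=h_2 .
\end{equation}
For bounded $\re\chi$ their first derivatives are $O(t^{5/4})$.

\emph{Comparison.} Let $(\varphi,m,0)=\mathbf u[0,q_2]$. The proofs of Lemmas \ref{transport} and \ref{conj} also apply on the body side with the weight $t^{5/4}\zeta^{-\beta}\ell^C$, which decays along characteristics. So $\varphi$, $m$ and their gradients are $O(t^{5/4}\zeta^{-\beta/2})$ on the body side. On the jet side they are $O(t^{5/4}\br W^C)$.

We claim that $T^{5/4}(m-m_\infty)\to0$ as $T_0\to\infty$, uniformly in $h$, in $T$ and for bounded $\re\chi$. If not, take a sequence of counterexamples at times $T_k$. Translate by $T_k$ and multiply by $T_k^{5/4}$. By equicontinuity, a subsequence of the domains and of the functions converges, up to the boundary. The coefficients $B$ and $j$ tend to one locally. Hence the limits of $(\varphi,m)$ and of $(\varphi_\infty,m_\infty)$ solve the first two equations of \eqref{limit} with the same source. Both pairs tend to zero as $W\to+\infty$. Integration along characteristics shows that they are equal, which is a contradiction.

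Interpolation with the bounds on first derivatives turns this into local convergence in the $\nu$-H\"older norm. For large $|\re\chi|$, the functions $\alpha m$ and $\alpha m_\infty$ decay faster than the weight $\omega_\varphi/\tau$ requires. So $\|(0,\alpha(m-m_\infty))\|_\FF\to0$. By \eqref{free} and \eqref{limit}, $\LL\mathbf u[0,q_2]-(0,h_2)\to0$ in $\FF$ for fixed $M'$.

The same argument applies to $q_1$ as $M'\to\infty$ with $T_0\ge M'$. The limiting source is now independent of $T$, so $\LL\mathbf u[0,q_1]-(0,q_1+\KK(0)q_1)\to0$. We take $q=q_1+q_2$, and choose first $M'$ and then $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $\|f\|_\FF\le1$, let $(\varphi_1,m_1,0)=\mathbf u[f]$, and put $s_0(T)=m_1(0,T)$. Lemma \ref{transport} gives $|s_0|\lesssim T^{-3/4-\beta/2}$. To compare $s_0(T)$ with $s_0(T')$, move from $W=0$ to $W=1+\Delta$, change the time there, and move back. The bound on $\nabla m_1$ gives
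$$|s_0(T)-s_0(T')|\lesssim t^{5/4}\Delta(1+\Delta)^{-(1+\beta)/2}\qquad(\Delta\le|T|/2).$$
For $\Delta\le1$ this follows directly from the bound on $\pa_Tm_1$.

Put $s_1(T)=s_0(T+M)$. By Cauchy's estimate, $s_1$ satisfies the hypotheses of Lemma \ref{abel}, up to a constant independent of $M$. Also $|s_1-s_0|\lesssim M^{1/2}t^{5/4}$. Integrating $\pa_\chi m_1$ gives $|m_1-s_1|\lesssim t^{5/4}(M^{1/2}+\zeta^{1-\beta})$ on the body side, and polynomial growth in $W$ on the jet side. Hence
$$h=\alpha(m_1-s_1)\in\mathcal C,\qquad\|h\|_{\mathcal C}\le C(M).$$
Take $(q,s)$ from Lemma \ref{local} and define
$$\mathcal Pf=\mathbf u[f]-\mathbf u_{s_1}+\mathbf u[0,q]+\mathbf u_s .$$
By \eqref{free} and Lemmas \ref{abel} and \ref{local},
$$\|\LL\mathcal Pf-f\|_\FF\le CM^{-\beta/2}+C(M)\ep_0\le\tfrac12,$$
if we choose $M$, then $\ep_0$, and then $T_0$.

It remains to check the bounds for $(\varphi,m,K)=\mathcal Pf$. Those on $\varphi$, $\nabla\varphi$, $\nabla m$ and $K'$ hold for each of the four terms. By construction, $|m|\lesssim t^{5/4}$ for $|\re\chi|\le1$. On the body side, integrating $\pa_\chi m$ gives $|m|\lesssim\ell^C\tilde\omega$ for $|W|\le|T|$, and Lemma \ref{transport} gives it for $|W|\ge|T|$. On the jet side we apply the last part of that lemma, together with Lemma \ref{conj}.

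Thus $\mathcal P(\LL\mathcal P)^{-1}$ is a right inverse with the stated bounds. Since $\LL$ commutes with $*$, we obtain $\mathcal R$ by averaging this operator with its conjugate.
\end{proof}

\end{document}
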